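\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\fq}{{\mathfrak q}}
\newcommand{\HH}{H_{\mathfrak m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\len}{\ell}
\newcommand{\Ack}{\operatorname{Ack}}
\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\bdeg}{\operatorname{bdeg}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\Sym}{\operatorname{Sym}}
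\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title[Regularity, degree, and codimension]
{Bounding Castelnuovo-Mumford regularity by degree and codimension: the order of growth}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Eisenbud and Goto conjectured that the coordinate ring of a projective variety of degree $d$ and codimension $c$ has regularity at most $d-c$. McCullough and Peeva disproved this. We describe what is true instead, for arbitrary varieties in any characteristic. The regularity is bounded by a function of $d-c$ alone, but no such function is primitive recursive. Its growth is governed by the quotient $d/c$: for the varieties with $\lfloor d/c \rfloor = k$, the optimal bound lies between the levels $k-3$ and $k-1$ of the Ackermann hierarchy. The main step is a structure theorem. It says that the ideal of the variety is generated by polynomials in boundedly many forms of degree at most $d/c$.
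\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{sec-intro}

Let $X$ be a nondegenerate projective variety of degree $d$ and codimension $c$ over an algebraically closed field, and let $A$ be its homogeneous coordinate ring. Eisenbud and Goto \cite{EG} conjectured that the Castelnuovo-Mumford regularity satisfies
\begin{equation} \label{eq-EG}
\reg A \leq d - c.
\end{equation}
This holds if $A$ is Cohen-Macaulay, for curves \cite{GLP}, and for smooth complex surfaces \cite{La}. It also becomes correct in general if $d$ is replaced by an extended degree $\Deg A$ in the sense of Vasconcelos \cite{Va}. Indeed, Doering, Gunston, and Vasconcelos \cite{DGV} proved $\reg A < \Deg A$, and Nagel's hyperplane section theorem \cite{Na} yields
\begin{equation} \label{eq-ext}
\reg A \leq \Deg A - c.
\end{equation}
This leaves open the question behind these estimates: how large can the regularity, or the extended degree, be in terms of the classical invariants $d$ and $c$?

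McCullough and Peeva \cite{MP} showed that there is no polynomial bound (cf.\ also \cite{Ch}). By \cite{Mc2}, every bound has at least doubly exponential growth. On the other hand, Caviglia, Chardin, McCullough, Peeva, and Varbaro \cite{CCMPV} deduced from the work of Ananyan and Hochster \cite{AH} that some bound in terms of $d$ exists. In order to discuss its size we use the Ackermann hierarchy
$$
\Ack_0 (m) = 2m, \qquad \Ack_{j+1}(1) = 2, \qquad \Ack_{j+1}(m+1) = \Ack_j (\Ack_{j+1}(m)).
$$
Thus $\Ack_1(m) = 2^m$, and $\Ack_2(m)$ is a tower of height $m$. In Knuth's notation $\Ack_j(m) = 2 \uparrow^j m$. We call $j$ the {\it level}. Caviglia, Liang, and Meng \cite{CLM} obtained the explicit bound $\reg A \leq (dc) \uparrow^{d^2c^2-1} (c+3)$ for $c \geq 2$. Its level is $d^2c^2-1$.

In this note we find the correct level up to an error of two. It is given by the quotient $d/c$, which is familiar from Castelnuovo's bound for the genus of a curve. Let $c \geq 2$ and put $k = \lfloor d/c \rfloor$. We show in Corollary \ref{cor-main} that
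\begin{equation} \label{eq-upper}
\reg A \leq 2^{2^N} \qquad \mbox{where} \quad N = \Ack_{k-1} \big( 625 \, (d-c)^6 \big).
\end{equation}
If $k \geq 3$, the two exponentials do not affect the level. Conversely, for all $k \geq 3$ and $m \geq 2$, Theorem \ref{thm-lower} provides a variety of codimension $2km+1$ with $\lfloor d/c \rfloor = k$ and
\begin{equation} \label{eq-lower}
\reg A > \Ack_{k-3} (m).
\end{equation}

Estimate (\ref{eq-upper}) says in particular that the qualitative content of (\ref{eq-EG}) is true: the regularity of a variety is bounded by a function of $d-c$ alone. To our knowledge, even the existence of such a function is new. The bound is doubly exponential if $d < 2c$, and it is primitive recursive on every class of varieties where $d/c$ is bounded. By (\ref{eq-lower}), no primitive recursive function of $d$ works for all varieties.

The main new ingredient is Theorem \ref{thm-structure}. The earlier upper bounds start from equations of $X$ of degree $d$ and break them up into forms of smaller degree, which costs at least one level for each degree. We show that the forms of degree larger than $d/c$ never have to be considered. For this we fix a curve section $C$ of $X$ and study the limits of the surface sections through $C$. B\'ezout's theorem implies that such a surface is the cone over $C$ as soon as it has contact of order larger than $d/c$ with this cone. As a consequence, all coefficients of the equations of $X$ are integral over those of degree at most $d/c$. Varying the extensions of a fixed linear section is an idea from the proofs of the Babylonian tower theorems \cite{BV}, \cite{CT}.

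Sections \ref{sec-ext} and \ref{sec-small} are preparatory. They contain quantitative versions of arguments due to Mumford and to Ananyan and Hochster. The structure theorem is proved in Section \ref{sec-structure}. It gives bounds of level $k-1$ in terms of $d$ for the projective dimension, the smallest extended degree, and the regularity. The passage from $d$ to $d-c$ needs a different method and is carried out in Section \ref{sec-large}. The examples are constructed in Section \ref{sec-lower}. We do not decide which of the levels $k-3$, $k-2$, $k-1$ is the exact one. This and some other questions are collected in Section \ref{sec-open}.


\section{Comparison with the extended degree} \label{sec-ext}

In this section we bound the regularity and the smallest extended degree in terms of $d-c$ and the projective dimension. First we fix the notation.

Throughout, $K$ is an algebraically closed field of arbitrary characteristic. A {\it variety} is an integral closed subscheme $X \subset \PP^{n+c}$ of dimension $n \geq 1$ and codimension $c \geq 1$ that does not lie in a hyperplane. Its homogeneous coordinate ring is $A = R/P$, where $R$ is a standard graded polynomial ring. Its degree is $d$, and we put
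$$
\delta := d - c \geq 1.
$$
By Bertini's theorems (\cite{Jo}, Th\'eor\`eme 6.3), a general hyperplane section of $X$ is a variety with the same $d$ and $c$ if $n \geq 2$. If $n = 1$ it consists of $d$ distinct points spanning $\PP^c$.

The regularity of a finitely generated graded module $M$ is
$$
\reg M = \max \{ i + j \mid [\HH^i(M)]_j \neq 0 \}.
$$
If $M$ is finite over a subring generated by linear forms, then its local cohomology, hence its regularity and its depth, can be computed over this subring. Length is denoted by $\len$.

An {\it extended degree} is a numerical function $\Deg$ on finitely generated graded modules that agrees with the multiplicity on Cohen-Macaulay modules and satisfies
$$
\Deg M = \Deg M/\HH^0(M) + \len (\HH^0(M)), \qquad \Deg M \geq \Deg M/lM,
$$
the latter if $\depth M > 0$ and $l$ is a general linear form. Gunston \cite{Gu} showed that there is an extended degree $\bdeg$ for which the last inequality is always an equality, and that it is the smallest one (cf.\ \cite{Na}, Theorem 4.1 and Lemma 4.2).

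The functions $\Ack_j(m)$ are strictly increasing in $m$ and nondecreasing in $j$, and $\Ack_j(m) \geq 2^m$ if $j \geq 1$. By definition, the $i$-fold iterate of $\Ack_{j-1}$ maps $\Ack_j(m)$ to $\Ack_j(m+i)$. In particular,
\begin{equation} \label{eq-absorb}
2^{2^{\Ack_j(m)}} \leq \Ack_j (m+2) \quad \mbox{if } j \geq 2.
\end{equation}

\begin{lemma} \label{lem-ext}
Let $A$ be the coordinate ring of a variety of codimension $c$ or of a finite set spanning $\PP^c$. Then $\reg A \leq \Deg A - c$ for every extended degree.
\end{lemma}

\begin{proof}
According to \cite{Na}, Theorem 2.5, one has
$$
\Deg M/lM - \reg M/lM \leq \Deg M - \reg M
$$
if $\dim M > 0$ and $l$ is a general linear form. Hence $\Deg A - \reg A \geq \len (\bar A) - \reg \bar A$, where $\bar A$ is a general artinian reduction of $A$. The Hilbert function of $\bar A$ begins with $1, c$ and is positive up to degree $\reg \bar A$. Thus $\len (\bar A) \geq c + \reg \bar A$.
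\end{proof}

Let $Z$ be a general zero-dimensional linear section of $X$. Its Hilbert function satisfies $h_Z(1) = c+1$ and increases strictly until it reaches $d$. Therefore
\begin{equation} \label{eq-points}
\sum_{j \geq 1} (d - h_Z(j)) \leq \binom{\delta}{2}.
\end{equation}

The next result is an adaptation of Mumford's induction (cf.\ \cite{BM}, \cite{Ho}). Note that $\pd A - c = \dim A - \depth A$.

\begin{proposition} \label{prop-mumford}
Let $X$ be a variety and put $p = \pd A - c$. Then
$$
\reg A \leq \bdeg A - c \leq \delta^{2^p}.
$$
\end{proposition}

\begin{proof}
Let $l$ be a general linear form, and let $A'$ be the quotient of $A/lA$ by $\HH^0(A/lA)$. This is the coordinate ring of the hyperplane section. If $\depth A \geq 2$ then $A' = A/lA$, and passing to $A'$ changes neither $\bdeg$ nor $p$. If $\depth A = 1$ then $p = n$. Hence it suffices to prove $\bdeg A - c \leq \delta^{2^n}$, where we also allow the case $n = 0$ of the set $Z$. Put
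$$
u(A) = \bdeg A - c, \qquad \mu(A) = \sum_{j \geq 1} \dim_K [\HH^1(A)]_j, \qquad v(A) = u(A) + \mu(A).
$$
If $n = 0$ then $u(A) = \delta$, and (\ref{eq-points}) gives $v(A) \leq \delta^2$.

Let $n \geq 1$. Since $X$ is integral, $\HH^1(A)$ is concentrated in the degrees $1,\ldots,\reg A - 1$. The exact sequence
$$
0 \to \HH^0(A/lA) \to \HH^1(A)(-1) \stackrel{l}{\longrightarrow} \HH^1(A) \to \HH^1(A')
$$
shows that
$$
\lambda := \len (\HH^0(A/lA)) = \len (\HH^1(A)/l \HH^1(A)) \leq \mu(A').
$$
Thus $u(A) = u(A') + \lambda \leq v(A')$. As a $K[l]$-module, $\HH^1(A)$ is generated by $\lambda$ elements, so its graded components have dimension at most $\lambda$. Using Lemma \ref{lem-ext} we get
$$
\mu(A) \leq (u(A) - 1) \lambda \leq (v(A') - 1) \, v(A').
$$
Hence $v(A) \leq v(A')^2$. By induction $v(A') \leq \delta^{2^n}$, and so $u(A) \leq \delta^{2^n}$.
\end{proof}


\section{Small subalgebras} \label{sec-small}

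Ananyan and Hochster \cite{AH} proved that $m$ forms of degree at most $k$ lie in a subalgebra generated by a prime sequence of bounded length. We need a bound of level $k-1$ for this length. It is obtained by running their algorithm with a linear estimate in each step.

In this section $S$ is any standard graded polynomial ring over $K$. A {\it prime sequence} is a regular sequence of forms of positive degree that generates a prime ideal. We include the proof of the following fact from \cite{AH}.

\begin{lemma} \label{lem-prime}
Let $g_1,\ldots,g_s \in S$ be a prime sequence. Then $S$ is free over the polynomial ring $Q = K[g_1,\ldots,g_s]$. For every prime ideal $\fq \subset Q$, the ideal $\fq S$ is prime and has the same height as $\fq$.
\end{lemma}

\begin{proof}
Freeness holds for every regular sequence of forms, and it implies the claim about the height. It also shows that $S/\fq S$ embeds into
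$$
(S \otimes_K L)/(g_1 - a_1,\ldots,g_s - a_s),
$$
where $L$ is the quotient field of $Q/\fq$ and $a_i \in L$ is the class of $g_i$. Filter this ring by degree. Since the $g_i$ form a regular sequence, the associated graded ring is $S/(g_1,\ldots,g_s) \otimes_K L$. This is a domain because $K$ is algebraically closed. Hence so is $S/\fq S$.
\end{proof}

Linear estimates like the next one go back to Schmidt \cite{Sch}. The use of a Taylor expansion follows him and Kazhdan, Lampert, and Polishchuk \cite{KLP}.

\begin{lemma} \label{lem-collapse}
Let $g_1,\ldots,g_s \in S$ be linearly independent forms of positive degree that are not a prime sequence. Then, for some $j \geq 2$, a nontrivial linear combination of those $g_i$ that have degree $j$ is a sum of at most $2s(j-1)$ products of two forms of positive degree.
\end{lemma}

\begin{proof}
Let $V$ be the zero set of the $g_i$ in affine space. For $\lambda \in \PP^{s-1}$ let $V_{\lambda} \subset V$ be the set where the differential of $\sum \lambda_i g_i$ vanishes. Suppose that each nonempty $V_{\lambda}$ has codimension at least $2s+1$ in affine space. Then the union of these sets has codimension at least $s+2$. By the Jacobian criterion, $S/(g_1,\ldots,g_s)$ is a complete intersection of codimension $s$ that is regular in codimension one. Being normal and graded, it is a domain. This contradicts the assumption.

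Hence some $V_{\lambda}$ has a component of codimension $\sigma \leq 2s$. Let $\varphi_1,\ldots,\varphi_{\sigma}$ be local equations of this component at one of its smooth points $q$. The polynomial $f = \sum \lambda_i g_i$ vanishes on it, so $f = \sum \varphi_a \psi_a$ in the completed local ring at $q$. The differentials of the $\varphi_a$ are independent at $q$, whereas that of $f$ is zero. Therefore $\psi_a (q) = 0$ for all $a$, and $j := \deg f \geq 2$. Now take the part of degree $j$ of the Taylor expansion at $q$. For $f$ this is its form of top degree. For each $\varphi_a \psi_a$ it is a sum of at most $j-1$ products of two forms of positive degree.
\end{proof}

\begin{proposition} \label{prop-small}
Let $k \geq 1$ and $m \geq 4k$. Then every set of at most $m$ forms of degree at most $k$ in $S$ is contained in a subalgebra generated by a prime sequence of at most $\Ack_{k-1}(4m)$ forms of degree at most $k$.
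\end{proposition}

\begin{proof}
We keep a list of forms from which we always discard linearly dependent members. If the list has $s$ members and is not a prime sequence, we apply Lemma \ref{lem-collapse}. We remove one form of degree $j$ that occurs in the linear combination and add all the factors. We call this a {\it step of degree $j$}. The new list generates an algebra containing the old list, and it has at most $as$ members, where $a := 4k$. The process ends, because each step replaces a form by forms of smaller degree.

Denote by $B_j(s)$ the largest size of a list that can be reached from a list with at most $s$ members by steps of degree at most $j$. We have to show $B_k(m) \leq \Ack_{k-1}(4m)$. Clearly $B_1(s) \leq s$ and $B_2(s) \leq s a^s$. This settles the cases $k = 1, 2$.

Let $k \geq 3$ and put $\phi_j(s) = B_j(as)$. A sequence of steps of degree at most $j+1$ contains at most $s$ steps of degree $j+1$. Hence $B_{j+1}(s)$ is at most the value at $s$ of the $(s+1)$-fold iterate of $\phi_j$. We claim that
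\begin{equation} \label{eq-phi}
\phi_j(s) \leq \Ack_{j-1}(\Ack_{j-1}(s)) \quad \mbox{if } s \geq a \mbox{ and } 2 \leq j \leq k.
\end{equation}
Since $s \geq a \geq 8$, we have $\phi_2(s) \leq s^{s^2+2} \leq 2^{2^s}$. Assume (\ref{eq-phi}) for some $j < k$. Then $B_{j+1}(s)$ is at most the value of the $(2s+2)$-fold iterate of $\Ack_{j-1}$ at $s$. As $s \leq \Ack_j(s)$, we obtain
\begin{equation} \label{eq-B}
B_{j+1}(s) \leq \Ack_j (3s+2).
\end{equation}
It follows that $\phi_{j+1}(s) \leq \Ack_j(3s^2+2) \leq \Ack_j(2^s)$, which gives (\ref{eq-phi}) for $j+1$. Estimate (\ref{eq-B}) with $j = k-1$ completes the proof.
\end{proof}


\section{A structure theorem for varieties} \label{sec-structure}

The goal of this section is to show that a variety can be described using only a bounded number of forms of degree at most $d/c$. Its minimal equations may have much larger degree, but they can be chosen as polynomials in these forms.

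\begin{theorem} \label{thm-structure}
Let $X$ be a variety of degree $d$ and codimension $c \geq 2$ with ideal $P \subset R$. Put $k = \lfloor d/c \rfloor$. Then there is a subalgebra $Q \subset R$, generated by a prime sequence of at most
$$
c + 2 + \Ack_{k-1}(4d^3)
$$
forms of degree at most $k$, such that $P = (P \cap Q) R$.
\end{theorem}

\begin{proof}
If $n = 1$ we take $Q = R$. Let $n \geq 2$. The argument has four steps.
\smallskip

{\it Step 1}. We choose equations for $X$. Write
$$
R = K[x_0,x_1,y_1,\ldots,y_c,z_1,\ldots,z_{n-1}]
$$
with general coordinates. Then $C = X \cap \{z = 0\}$ is an integral curve of degree $d$ that spans $\PP^{c+1}$. The hyperplane $x_1 = 0$ meets $C$ in $d$ distinct points. At these points $x_0$ does not vanish, and each $y_i/x_0$ takes $d$ distinct values. Thus, the image of $C$ in the plane with coordinates $x_0, x_1, y_i$ is an irreducible curve of degree $d$. In particular:
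\begin{equation} \label{eq-noform}
\mbox{no nonzero form in $K[x,y_i]$ of degree less than $d$ vanishes on $C$.}
\end{equation}

The ring $A$ is finite of rank $d$ over $K[x,z]$. Let $f_i \in P \cap K[x,z][y_i]$ be the minimal polynomial of $y_i$. It is a form of degree at most $d$ that is monic in $y_i$. Let $f_i^0 \in K[x,y_i]$ be obtained from $f_i$ by setting $z = 0$. By (\ref{eq-noform}), the degree of $f_i$ is $d$. Moreover, $\partial f_i^0/\partial y_i$ is nonzero at the $d$ points above, hence at a general point of $C$. It follows that $f_1^0,\ldots,f_c^0$ generate the ideal of $C$ in $\PP^{c+1}$ locally at such a point. Write
$$
f_i = f_i^0 + \sum_{u} h_{i,u} \cdot u,
$$
where $u$ runs through the monomials in $x_0, x_1, y_i$ of degree less than $d$, and $h_{i,u} \in K[z]$ is a form of degree $d - \deg u$.

Let $W$ be the closure of the image of the map that sends $a \in K^{n-1}$ to $h(a) := (h_{i,u}(a))_{i,u}$. Its coordinate ring is the graded subalgebra $K[h] \subset K[z]$ generated by all the $h_{i,u}$. To a point $\zeta = (\zeta_{i,u})$ of $W$ we associate the forms
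$$
f_i^{\zeta} = f_i^0 + \sum_u \zeta_{i,u} \, t^{d - \deg u} \, u \; \in K[x,y,t].
$$
We identify $\PP^{c+1}$ with the hyperplane $t = 0$ in $\PP^{c+2}$.
\smallskip

{\it Step 2}. For every $\zeta \in W$ there is an irreducible surface $Y \subset \PP^{c+2}$ such that
\begin{equation} \label{eq-surface}
\deg Y \leq d \quad \mbox{and} \quad C \subset Y \subset \{f_1^{\zeta} = \cdots = f_c^{\zeta} = 0\}.
\end{equation}

Suppose first that $\zeta = h(a)$ with $a \neq 0$. Consider the preimage of $X$ under the linear embedding $(x : y : t) \mapsto (x : y : ta)$. Its components have dimension at least two, and its intersection with $t = 0$ is $C$. Hence each component is a surface containing $C$. Such a component has degree at most $d$, and $f_i^{\zeta} = f_i(x,y_i,ta)$ vanishes on it.

The points $h(a)$ are dense in $W$. The Chow variety of two-dimensional cycles of degree at most $d$ in $\PP^{c+2}$ is projective. The two inclusions in (\ref{eq-surface}), read for the support of a cycle, are preserved when the cycle and $\zeta$ are specialized. Thus, a cycle with these properties exists for every $\zeta \in W$. Let $Y$ be one of its components that contains $C$.
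\smallskip

{\it Step 3}. Let $\zeta \in W$ be a point such that $\zeta_{i,u} = 0$ whenever $d - \deg u \leq k$. We claim that $\zeta = 0$.

The assumption means
\begin{equation} \label{eq-contact}
f_i^{\zeta} \equiv f_i^0 \mod t^{k+1}.
\end{equation}
Let $Y$ be as in Step 2. Let $\pi$ be the projection $(x : y : t) \mapsto (x : y)$, let $v$ be its center, and denote the closure of $\pi (Y \setminus \{v\})$ by $Y'$. Then $Y'$ is irreducible and contains $C$.

If $Y' = C$, then $Y$ is the cone over $C$ with vertex $v$. Hence the coefficient of each power of $t$ in $f_i^{\zeta}$ vanishes on $C$, and (\ref{eq-noform}) gives $\zeta = 0$.

Assume now that $Y'$ is a surface. Then $Y$ contains only finitely many lines through $v$. Let $H = \{l = 0\}$ be a general hyperplane in $\PP^{c+1}$. The curve $Y' \cap H$ is irreducible, and it contains the set $C \cap H$, which spans $H \cong \PP^c$. Choose $c$ points of $C \cap H$ and a hyperplane $L = \{l = l' = 0\}$ of $H$ passing through them. Then $Y' \cap L$ is finite.

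Let $q$ be one of the chosen points. It is a general point of $C$, so the line joining $q$ and $v$ does not lie on $Y$. Together with the finiteness of $Y' \cap L$, this shows that $q$ is an isolated point of $Y \cap \{l = l' = 0\} \subset \PP^{c+2}$. We estimate its multiplicity. The matrix $(\partial f_i^{\zeta}/\partial y_j)$ is invertible at $q$. Hence the $f_i^{\zeta}$ define a smooth surface near $q$, which must be $Y$, and $t$ is a local equation of $C$ on $Y$. Since $H$ is transversal to $C$, the elements $l, t$ form a regular system of parameters of $\cO_{Y,q}$. In the local ring of $\PP^{c+1}$ at $q$, the maximal ideal is $(l, f_1^0,\ldots,f_c^0)$, and it contains $l'$. On $Y$ we have $f_i^0 = f_i^0 - f_i^{\zeta}$. Pulling back by $\pi$ and using (\ref{eq-contact}), we conclude that
$$
(l, l') \, \cO_{Y,q} \subset (l, t^{k+1}) \, \cO_{Y,q}.
$$
Thus, each of the $c$ points has intersection multiplicity at least $k+1$. By B\'ezout's theorem, the multiplicities of the isolated points add up to at most $\deg Y$. We obtain $c(k+1) \leq d$, contrary to the definition of $k$. The claim follows.
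\smallskip

{\it Step 4}. Let $G$ be the set of those forms $h_{i,u}$ that have degree at most $k$. By Step 3, the ring $K[h]/(G)$ has finite length. Hence $K[h]$ is a finite module over $K[G]$ by the graded version of Nakayama's lemma. The set $G$ has at most $c k \binom{d+1}{2} \leq d^3$ elements, and $d^3 \geq 4k$. Proposition \ref{prop-small} provides a prime sequence $g_1,\ldots,g_s \in K[z]$ of forms of degree at most $k$ such that
$$
G \subset K[g_1,\ldots,g_s] \quad \mbox{and} \quad s \leq \Ack_{k-1}(4d^3).
$$
Put $Q = K[x,y,g_1,\ldots,g_s]$ and $\fq = P \cap Q$. The generators of $Q$ form a prime sequence in $R$. The class of $y_i$ in $A$ is integral over $K[x,h]$, thus also over $K[x,g]$. Therefore $\fq$ contains, for each $i$, a monic polynomial in $y_i$ with coefficients in $K[x,g]$. So $\fq$ has height at least $c$. By Lemma \ref{lem-prime}, $\fq R$ is a prime ideal of height at least $c$. It is contained in $P$, hence equal to $P$.
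\end{proof}

\begin{remark}
The degree $k$ cannot be lowered. Let $k \geq 2$ and let $P$ be generated by the ideal of a rational normal curve in $K[x_0,\ldots,x_c]$ and by $x_0^k + g$, where $g$ is a general form of degree $k$ in many further variables. Then $d = kc$. If $P$ is generated by polynomials in $s$ forms of degree less than $k$, then setting $x = 0$ shows that $g$ is a sum of $s$ products of forms of positive degree. Since $g$ defines a smooth hypersurface, it involves at most $2s$ variables.
\end{remark}

\begin{corollary} \label{cor-upper}
With the notation of Theorem \ref{thm-structure}, put $N = \Ack_{k-1}(5d^3)$. Then
$$
\pd A - c \leq N \quad \mbox{and} \quad \reg A + c \leq \bdeg A \leq 2^{2^N}.
$$
\end{corollary}

\begin{proof}
Put $N_0 = \Ack_{k-1}(4d^3)$. The graded domain $Q/\fq$ has positive dimension, so its projective dimension over $Q$ is at most $c + 1 + N_0$. Since $R$ is free over $Q$, we get $\pd A - c \leq N_0 + 1$. Now Proposition \ref{prop-mumford} gives
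$$
\bdeg A \leq c + \delta^{2^{N_0+1}} \leq d^{2^{N_0+1}} \leq 2^{2^{N_0 + 1 + d}},
$$
and $N_0 + 1 + d \leq N$.
\end{proof}


\section{Varieties of large codimension} \label{sec-large}

We now want to replace $d$ by $\delta = d - c$ in the regularity bound. The issue is the case where $\delta$ is fixed and $c$ is large. Here Lemma \ref{lem-ext} does not suffice.

\begin{example}
Let $X$ be an isomorphic projection from a point of a smooth rational normal scroll of dimension $n$ and large degree. Then $\delta = 2$. None of the general linear sections of $X$ of positive dimension is linearly normal. Thus, the number $\lambda$ in the proof of Proposition \ref{prop-mumford} is positive in each of the $n$ steps, and $\Deg A - c \geq n + 2$ for every extended degree.
\end{example}

We first show that the varieties in question are scrolls. For surfaces this is essentially Hartshorne's theorem on curves with high self-intersection \cite{Ha}. Put $V = [R]_1$.

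\begin{lemma} \label{lem-scroll}
Assume $n \geq 2$ and $d > 2\delta^2 + 3$. Then there are a smooth projective curve $\Gamma$ and an exact sequence of vector bundles
$$
0 \to \cM \to V \otimes \cO_{\Gamma} \to \cE \to 0,
$$
where $\cE$ has rank $n$ and degree $d$, such that $X$ is the image of $\PP(\cE)$.
\end{lemma}

\begin{proof}
Let $\Sigma = X \cap \Lambda$ be the section by a general linear space $\Lambda$ of dimension $c+2$. Let $\tilde \Sigma$ be its minimal resolution, with canonical class $\kappa$ and hyperplane class $H$. By (\ref{eq-points}), a general curve section of $X$ has arithmetic genus at most $\binom{\delta}{2}$. Its preimage in $\tilde \Sigma$ is integral and maps birationally onto it, so it has arithmetic genus $\gamma \leq \binom{\delta}{2}$. Our assumption gives $d > 4\gamma + 5$.

In particular, $\kappa H = 2\gamma - 2 - d < 0$. Hence $\tilde \Sigma$ is birationally ruled and $\kappa^2 \leq 9$. It follows that
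$$
(\kappa + H)^2 = \kappa^2 + 4\gamma - 4 - d < 0,
$$
so $\kappa + H$ is not nef. Since $H$ is nef, the cone theorem \cite{Mo} provides a $\kappa$-negative extremal ray on which $\kappa + H$ is negative. Such a ray is spanned by a $(-1)$-curve, by a line in $\tilde \Sigma = \PP^2$, or by a fiber of a $\PP^1$-bundle structure on $\tilde \Sigma$. In the first case the curve would be contracted in $\Sigma$, contrary to minimality. In the second case we would have $d \leq 4$. Thus, $\tilde \Sigma$ is a $\PP^1$-bundle whose fibers $F$ satisfy $HF = 1$. If there were a second covering family of lines $F'$, the Hodge index theorem would give $4 \geq d (F + F')^2 \geq 2d$. Therefore exactly one line of $\Sigma$ passes through a general point.

Now let $q$ be a general point of $X$. The lines on $X$ through $q$ form a closed subset of $\PP^{n+c-1}$. We have seen that it meets a general linear subspace of codimension $n-2$ in exactly one point. Hence $X$ contains exactly one $(n-1)$-plane through $q$. These planes form an irreducible curve in the Grassmannian. Let $\Gamma$ be its normalization and let $\cE$ be the tautological quotient bundle. Then $\PP(\cE) \to X$ is surjective and generically injective.

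In order to obtain $\deg \cE = d$, it remains to show that this map is birational. This is automatic in characteristic zero. In general, consider the rational map from $\Gamma$ to the Grassmannian of lines in $\Lambda$ that is given by intersecting with $\Lambda$. It is generically injective. Its differential at a general point is nonzero, because a nonzero linear map on an $n$-dimensional vector space has nonzero restriction to a general two-dimensional subspace. Thus, it is birational onto the curve of rulings of $\Sigma$. The birational map $\tilde \Sigma \to \Sigma$ factors through the universal line over this curve. Hence the fiber of $\PP(\cE) \to X$ over a general point of $\Sigma$ is a reduced point.
\end{proof}

By Caviglia and Sbarra \cite{CS}, a homogeneous ideal in $r \geq 2$ variables that is generated in degree at most $D$ has regularity at most $(2D)^{2^{r-2}}$. We need a crude version for modules.

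\begin{lemma} \label{lem-module}
Let $M$ be a graded module over a polynomial ring $T$ in $p$ variables. Suppose it has a presentation with $b$ generators whose degrees lie between $0$ and $e$, and with relations of degree at most $e$. Then $\reg M \leq (2(b+e+1))^{2^{p+1}}$.
\end{lemma}

\begin{proof}
If the $i$-th generator has degree $e_i$, we represent it by the monomial $m_i = u^i v^{b-i} w^{e_i}$ in three new variables. Let $J \subset T[u,v,w]$ be generated by
$$
(u,v)^{b+1}, \quad w^{e+1}, \quad (u,v,w) \cdot (m_1,\ldots,m_b),
$$
and the relations of $M$, written in terms of the $m_i$. Then $J$ is generated in degree at most $b+e+1$. The quotient by $J$ is a finite $T$-module that has $M(-b)$ as a direct summand.
\end{proof}

\begin{theorem} \label{thm-large}
If $X$ is a variety with $d > 2\delta^2 + 3$, then $\reg A \leq 2^{2^{4\delta}}$.
\end{theorem}

\begin{proof}
Passing from a cone to its base does not change $d$, $c$, or the regularity. So we may assume that $X$ is not a cone. By Proposition \ref{prop-mumford} we may also assume $n \geq 2$. We use the notation of Lemma \ref{lem-scroll}. Since $X$ is nondegenerate and not a cone, we have $H^0(\cM) = 0$ and $H^0(\cE^*) = 0$.
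\smallskip

{\it Step 1}. Suppose that $\Gamma$ has genus $g \geq 1$. We show that $n \leq 2\delta - 2$. Then the assertion follows from Proposition \ref{prop-mumford}.

We have $h^0(\cE) \geq n + c + 1 = n + d - (\delta - 1)$. By Riemann-Roch,
$$
h^0(\omega_{\Gamma} \otimes \cE^*) \geq ng - (\delta - 1).
$$
Using $n$ general sections of $\cE$ we embed $\cE^*$ into $\cO_{\Gamma}^n$. Then $H^0(\omega_{\Gamma} \otimes \cE^*)$ is a subspace of codimension at most $\delta - 1$ in $H^0(\omega_{\Gamma}) \otimes K^n$. Choose sections $\eta_1, \eta_2$ of $\omega_{\Gamma}$ without common zero. If $n > 2\delta - 2$, there is a vector $0 \neq e \in K^n$ such that $\eta_1 \otimes e$ and $\eta_2 \otimes e$ both lie in this subspace. But then $e$ is a global section of $\cE^*$, a contradiction.
\smallskip

{\it Step 2}. From now on $\Gamma = \PP^1$. The ring $B = H^0(\Sym \cE)$ is the coordinate ring of a rational normal scroll, so $\reg B \leq 1$. Put $M = B/A$. Then
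$$
\reg A \leq \max \{1, \reg M + 1\}.
$$
We determine a presentation of $M$. The bundle $\cM$ has rank $c+1$ and degree $-d$. Write
$$
\cM = \cO(-1)^{c+1-t} \oplus \cN, \qquad \cN = \bigoplus_{i=1}^t \cO(-b_i), \quad b_i \geq 2.
$$
Then $\sum (b_i - 1) = \delta - 1$. In particular, $t \leq \delta - 1$, and
\begin{equation} \label{eq-N}
h^1(\cN(j)) \leq \delta - 1 \mbox{ if } j \geq 0, \qquad H^1(\cN(j)) = 0 \mbox{ if } j \geq \delta - 1.
\end{equation}
Let $\cF$ be the quotient of $V \otimes \cO$ by $\cO(-1)^{c+1-t}$. It is a globally generated bundle with $H^0(\cF) = V$. Hence $R \to H^0(\Sym \cF)$ is surjective and $H^1(\Sym \cF) = 0$. Since $\cE = \cF/\cN$, the Koszul complex
$$
\textstyle \bigwedge^2 \cN \otimes \Sym \cF \to \cN \otimes \Sym \cF \to \Sym \cF \to \Sym \cE \to 0
$$
is exact. The functor $H^1$ is right exact on a curve, so we get
\begin{equation} \label{eq-pres}
M \cong \coker \big( H^1({\textstyle \bigwedge^2} \cN \otimes \Sym \cF) \to H^1(\cN \otimes \Sym \cF) \big).
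\end{equation}
Here $\bigwedge^i \cN \otimes \Sym^j \cF$ is placed in degree $i+j$. If $\delta = 1$ then $M = 0$. Thus, let $\delta \geq 2$.
\smallskip

{\it Step 3}. We decompose $M$ into modules with presentations of bounded size. Write $\cF = \bigoplus_{\nu} \cO(a_{\nu}) w_{\nu}$, and consider $w_{\nu}$ as a variable of degree one and {\it weight} $a_{\nu} \geq 0$. A monomial of weight $j$ in these variables corresponds to a summand $\cO(j)$ of $\Sym \cF$. By (\ref{eq-N}), only monomials of weight at most $\delta - 2$ contribute to the target of the map in (\ref{eq-pres}). This map does not decrease weights, so we may discard the other monomials in its source as well. In particular, $M$ is finite over the subring $T \subset R$ generated by the variables of weight zero.

The map $\cN \to \cF$ has components $\sigma_{\nu} \in \Hom(\cN, \cO(a_{\nu}))$, and
$$
\dim_K \Hom(\cN, \cO(a)) = \sum_i (a + b_i + 1) \leq (\delta - 1)(a+3).
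$$
After a linear change among the variables of weight $a$, we may assume that $\sigma_{\nu} \neq 0$ for at most $(\delta-1)(a+3)$ of them. We call $w_{\nu}$ {\it active} if $\sigma_{\nu} \neq 0$ and $a_{\nu} \leq \delta - 2$. There are fewer than $\delta^3$ active variables. At most $3\delta - 3$ of them have weight zero. Let $T_0 \subset T$ be the ring generated by the latter.

The map in (\ref{eq-pres}) multiplies monomials only by active variables. Hence it is a direct sum of maps indexed by the monomials in the other variables. As a $T$-module, $M$ is therefore a direct sum of modules
$$
(M_m \otimes_{T_0} T)(- \deg m),
$$
where $m$ runs through the monomials of weight at most $\delta - 2$ in the inactive variables of positive weight. Note that $\deg m \leq \delta - 2$. If $m$ has weight $j$, then the $T_0$-module $M_m$ is generated by the spaces $H^1(\cN(j + j')) \cdot m'$, where $m'$ is a monomial of weight $j' \leq \delta - 2$ in the active variables of positive weight. Thus, $M_m$ has a presentation with at most $(\delta - 1) \delta^{3(\delta-2)}$ generators, in which generators and relations have positive degree at most $\delta$. Lemma \ref{lem-module} gives
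$$
\reg M_m \leq (\delta^{3\delta})^{2^{3\delta - 2}}.
$$
Adding $\delta - 1$, we obtain $\reg A \leq \delta^{\delta \cdot 2^{3\delta}} \leq 2^{2^{4\delta}}$.
\end{proof}

Together with the results of the previous section, this gives the announced bound.

\begin{corollary} \label{cor-main}
Let $X$ be a variety of degree $d$ and codimension $c \geq 2$, and put $k = \lfloor d/c \rfloor$. Then
$$
\reg A \leq 2^{2^N} \qquad \mbox{where} \quad N = \Ack_{k-1} \big( 625 \, (d-c)^6 \big).
$$
If $k \geq 3$, then $\reg A \leq \Ack_{k-1} \big( 625 \, (d-c)^6 + 2 \big)$.
\end{corollary}

\begin{proof}
If $d \leq 5\delta^2$ we use Corollary \ref{cor-upper}. Otherwise $d > 2\delta^2 + 3$, and Theorem \ref{thm-large} applies. The last claim follows from (\ref{eq-absorb}).
\end{proof}


\section{Varieties with large regularity} \label{sec-lower}

In this section we show that the level in Corollary \ref{cor-main} cannot be lowered by more than two. We first construct ideals with few generators and large regularity. Then we make them appear in the local cohomology of a variety whose quotient $d/c$ is close to the degree of the generators.

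The following operation is a variant of a construction in \cite{Mc1} and \cite{B+}. What matters here is that two forms share the same nilpotent variables, so that the operation can be iterated with a gain.

\begin{lemma} \label{lem-trade}
Let $J = J_0 + (g_1,\ldots,g_{2q})$ be a homogeneous ideal in a polynomial ring $S$, where $J_0$ is homogeneous and the $g_i$ are forms of the same degree. Let $e \geq 2$, and consider in $S' = S[v_1,\ldots,v_q]$ the ideal
$$
J' = J_0 S' + \Big( v_1^e,\ldots,v_q^e, \; \sum_{i=1}^q v_i g_i, \; \sum_{i=1}^q v_i g_{q+i} \Big).
$$
Then $\reg S'/J' \geq \reg S/J$ and $\pd S'/J' \geq \pd S/J$.
\end{lemma}

\begin{proof}
The ring $S'/J'$ is a finite $S$-module, and it is graded by the degree in the $v_i$. The component of degree $q(e-1)$ is generated by $w = (v_1 \cdots v_q)^{e-1}$. Modulo the powers $v_i^e$, the products of $w/v_i$ with the last two generators of $J'$ are $g_i w$ and $g_{q+i} w$. Hence this component is isomorphic to $(S/J)(-q(e-1))$. It is a direct summand, and both claims follow by taking local cohomology.
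\end{proof}

We say that some generators of an ideal can be {\it traded} for other forms if the latter arise from them by repeated use of Lemma \ref{lem-trade}, while the remaining generators are kept.

\begin{lemma} \label{lem-ideals}
Let $D \geq 2$ and $m \geq 2$. There is an ideal $J$ in a polynomial ring $S$ that is generated by $2m$ nonzero forms of degree $D$ such that both $\reg S/J$ and $\pd S/J$ are at least $\Ack_{D-2}(m)$.
\end{lemma}

\begin{proof}
We show that any $\Ack_{D-2}(m)$ quadrics can be traded for $2m$ forms of degree $D$. The assertion follows by applying this to the squares of $\Ack_{D-2}(m)$ variables.

For $D = 2$ there is nothing to do. Let $D \geq 3$ and put $q = \Ack_{D-2}(m-1) \geq 2$. Then $\Ack_{D-2}(m) = \Ack_{D-3}(q)$. By induction on $D$, our quadrics can be traded for $2q$ forms of degree $D-1$. These can be traded for two forms of degree $D$ and $q$ powers $v_i^e$. If $m = 2$ then $q = 2$, and we choose $e = D$. If $m > 2$ we choose $e = 2$. By induction on $m$, the $q$ squares can be traded for $2m - 2$ forms of degree $D$.
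\end{proof}

\begin{theorem} \label{thm-lower}
Let $k \geq 3$, $m \geq 2$, and $c \geq 4m$. Then there is a variety of codimension $c$ and degree $d = k(c+2m)$ such that
$$
\reg A > \Ack_{k-3}(m) \quad \mbox{and} \quad \pd A - c \geq \Ack_{k-3}(m).
$$
If $c > 2km$, then $\lfloor d/c \rfloor = k$.
\end{theorem}

\begin{proof}
The variety will be a hypersurface section of a cone over a monomial curve. Put $p = 2m$ and $e = c + p \geq 3p$. Let $B_0$ be the $e$-th Veronese subring of $K[s,t]$ with its standard grading. Let $A_0 \subset B_0$ be generated by the $c+1$ monomials $s^{e-a} t^a$ with $a$ in
$$
\Omega = \{0,\ldots,p-1\} \cup \{2p,\ldots,e\}.
$$
The sums of two elements of $\Omega$ are all the integers from $0$ to $2e$ except $2p-1$. For $j \geq 3$, the sums of $j$ elements are all the integers from $0$ to $je$. Hence $B_0/A_0$ has a basis consisting of the classes
$$
\xi_b = s^{e-b} t^b \quad (p \leq b \leq 2p-1) \qquad \mbox{and} \qquad \eta = s^{2e-2p+1} t^{2p-1},
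$$
of degree one and two, respectively.

Let $J = (g_0,\ldots,g_{p-1})$ be an ideal as in Lemma \ref{lem-ideals} with $D = k-1$. We consider it in a polynomial ring $S$ that has two more variables $z_1, z_2$. Put
$$
F = \sum_{a=0}^{p-1} s^{e-a} t^a g_a + t^e z_1 z_2^{k-2} \; \in A_0 \otimes_K S.
$$
This element has degree $k$. It is irreducible in $S[s,t]$, since it is linear in $z_1$ with coprime coefficients. As $B_0 \otimes S$ is a direct summand of $S[s,t]$, the ring $B = (B_0 \otimes S)/(F)$ is a domain. It is Cohen-Macaulay, of dimension $\dim S + 1$ and multiplicity $ke$.

Let $A$ be the image of $A_0 \otimes S$ in $B$. It is a standard graded domain of embedding dimension $\dim S + c + 1$. The module $B/A$ is the cokernel of multiplication by $F$ on $(B_0/A_0) \otimes S$. We have $F \xi_b = g_{2p-1-b} \, \eta$ and $F \eta = 0$. This gives an isomorphism of $S$-modules
$$
B/A \cong S(-1)^p \oplus (S/J)(-2).
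$$
In particular, $\dim B/A < \dim B$. Thus, $A$ is the coordinate ring of a variety of codimension $c$ and degree $ke$. Since $B$ is Cohen-Macaulay, $\HH^i(B/A)$ embeds into $\HH^{i+1}(A)$ for all $i$. Therefore
$$
\reg A \geq \reg S/J + 3 \quad \mbox{and} \quad \depth A \leq \depth S/J + 1.
$$
The second inequality is equivalent to $\pd A - c \geq \pd S/J$.
\end{proof}

By Lemma \ref{lem-ext}, every extended degree of these rings exceeds $\Ack_{k-3}(m)$, too. Thus, for $k \geq 3$, the level of each of the bounds in Corollary \ref{cor-upper} is optimal up to two. Finally, we can describe the function that has to replace $d-c$ in the Eisenbud-Goto inequality.

\begin{corollary} \label{cor-Phi}
Let $\Phi(\delta)$ be the supremum of $\reg A$ over all varieties with $d - c \leq \delta$. Then $\Phi(\delta)$ is finite, and for $\delta \geq 54$ we have
$$
\Ack_{\lfloor \delta/18 \rfloor - 3}(3) < \Phi(\delta) \leq \Ack_{\lfloor \delta/2 \rfloor} (625 \, \delta^6 + 2).
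$$
No primitive recursive function of the degree bounds the regularity of all varieties of codimension $12$.
\end{corollary}

\begin{proof}
A hypersurface satisfies $\reg A = d - c$. If $c \geq 2$, then $\lfloor d/c \rfloor - 1 \leq \lfloor \delta/2 \rfloor$. Hence finiteness and the upper bound follow from Corollary \ref{cor-main} and (\ref{eq-absorb}). Theorem \ref{thm-lower} with $m = 3$ and $c = 12$ provides, for each $k \geq 3$, a variety of degree $18k$ with $\reg A > \Ack_{k-3}(3)$. This gives the lower bound. It also gives the last claim, because $j \mapsto \Ack_j(3)$ eventually exceeds every primitive recursive function.
\end{proof}


\section{Comments and open problems} \label{sec-open}

For the varieties with $\lfloor d/c \rfloor = k$ we have located the level of the optimal bound between $k-3$ and $k-1$. Its exact value remains open. Only one form of degree $k$ occurs in the construction of Theorem \ref{thm-lower}, whereas our proof of Theorem \ref{thm-structure} allows the number of such forms to grow with $d$. One could try to improve the upper bound by controlling this number.

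For small $k$ more precise questions make sense. If $d < 2c$, then Theorem \ref{thm-structure} says that $X$ either has dimension $O(d^3)$ or is a cone over such a variety, and our regularity bound is doubly exponential. If $d < 3c$ it is triply exponential. We have no lower bounds in these two cases. In particular, we do not know whether there is a polynomial bound in $d-c$ if $d < 2c$.

The examples in Section \ref{sec-lower} are not normal, and their dimension is huge. Large dimension is unavoidable by Proposition \ref{prop-mumford}. Our results do not decide the Eisenbud-Goto conjecture for smooth varieties.


\begin{thebibliography}{99}

\bibitem{AH} T.\ Ananyan, M.\ Hochster, {\it Small subalgebras of polynomial rings and Stillman's conjecture}, J.\ Amer.\ Math.\ Soc.\ {\bf 33} (2020), 291--309.

\bibitem{BV} W.\ Barth, A.\ Van de Ven, {\it A decomposability criterion for algebraic $2$-bundles on projective spaces}, Invent.\ Math.\ {\bf 25} (1974), 91--106.

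\bibitem{BM} D.\ Bayer, D.\ Mumford, {\it What can be computed in algebraic geometry?}, in: Computational algebraic geometry and commutative algebra (Cortona, 1991), Cambridge Univ.\ Press, 1993, 1--48.

\bibitem{B+} J.\ Beder, J.\ McCullough, L.\ N\'u\~nez-Betancourt, A.\ Seceleanu, B.\ Snapp, B.\ Stone, {\it Ideals with larger projective dimension and regularity}, J.\ Symbolic Comput.\ {\bf 46} (2011), 1105--1113.

\bibitem{CCMPV} G.\ Caviglia, M.\ Chardin, J.\ McCullough, I.\ Peeva, M.\ Varbaro, {\it Regularity of prime ideals}, Math.\ Z.\ {\bf 291} (2019), 421--435.

\bibitem{CLM} G.\ Caviglia, Y.\ Liang, C.\ Meng, {\it Explicit Stillman bounds for all degrees}, arXiv:2507.19617.

\bibitem{CS} G.\ Caviglia, E.\ Sbarra, {\it Characteristic-free bounds for the Castelnuovo-Mumford regularity}, Compos.\ Math.\ {\bf 141} (2005), 1365--1373.

\bibitem{Ch} J.\ Choe, {\it Castelnuovo-Mumford regularity of unprojections and the Eisenbud-Goto regularity conjecture}, arXiv:2206.06151.

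\bibitem{CT} I.\ Coand\u{a}, G.\ Trautmann, {\it The splitting criterion of Kempf and the Babylonian tower theorem}, Comm.\ Algebra {\bf 34} (2006), 2485--2488.

\bibitem{DGV} L.\ R.\ Doering, T.\ Gunston, W.\ Vasconcelos, {\it Cohomological degrees and Hilbert functions of graded modules}, Amer.\ J.\ Math.\ {\bf 120} (1998), 493--504.

\bibitem{EG} D.\ Eisenbud, S.\ Goto, {\it Linear free resolutions and minimal multiplicity}, J.\ Algebra {\bf 88} (1984), 89--133.

\bibitem{GLP} L.\ Gruson, R.\ Lazarsfeld, C.\ Peskine, {\it On a theorem of Castelnuovo, and the equations defining space curves}, Invent.\ Math.\ {\bf 72} (1983), 491--506.

\bibitem{Gu} T.\ Gunston, {\it Cohomological degrees, Dilworth numbers and linear resolution}, Ph.D.\ thesis, Rutgers University, 1998.

\bibitem{Ha} R.\ Hartshorne, {\it Curves with high self-intersection on algebraic surfaces}, Publ.\ Math.\ IH\'ES {\bf 36} (1969), 111--125.

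\bibitem{Ho} L.\ T.\ Hoa, {\it Finiteness of Hilbert functions and bounds for Castelnuovo-Mumford regularity of initial ideals}, Trans.\ Amer.\ Math.\ Soc.\ {\bf 360} (2008), 4519--4540.

\bibitem{Jo} J.-P.\ Jouanolou, {\it Th\'eor\`emes de Bertini et applications}, Progress in Math.\ {\bf 42}, Birkh\"auser, 1983.

\bibitem{KLP} D.\ Kazhdan, A.\ Lampert, A.\ Polishchuk, {\it Schmidt rank and singularities}, Ukrainian Math.\ J.\ {\bf 75} (2024).

\bibitem{La} R.\ Lazarsfeld, {\it A sharp Castelnuovo bound for smooth surfaces}, Duke Math.\ J.\ {\bf 55} (1987), 423--429.

\bibitem{Mc1} J.\ McCullough, {\it A family of ideals with few generators in low degree and large projective dimension}, Proc.\ Amer.\ Math.\ Soc.\ {\bf 139} (2011), 2017--2023.

\bibitem{Mc2} J.\ McCullough, {\it Prime ideals and three-generated ideals with large regularity}, arXiv:2305.06532.

\bibitem{MP} J.\ McCullough, I.\ Peeva, {\it Counterexamples to the Eisenbud-Goto regularity conjecture}, J.\ Amer.\ Math.\ Soc.\ {\bf 31} (2018), 473--496.

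\bibitem{Mo} S.\ Mori, {\it Threefolds whose canonical bundles are not numerically effective}, Ann.\ of Math.\ {\bf 116} (1982), 133--176.

\bibitem{Na} U.\ Nagel, {\it Comparing Castelnuovo-Mumford regularity and extended degree: the borderline cases}, Trans.\ Amer.\ Math.\ Soc.\ {\bf 357} (2005), 3585--3603.

\bibitem{Sch} W.\ M.\ Schmidt, {\it The density of integer points on homogeneous varieties}, Acta Math.\ {\bf 154} (1985), 243--296.

\bibitem{Va} W.\ Vasconcelos, {\it The homological degree of a module}, Trans.\ Amer.\ Math.\ Soc.\ {\bf 350} (1998), 1167--1179.

\end{thebibliography}

\end{document}
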